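\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defin}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Blow-up with fractional horizontal viscosity]{On the finite time blow-up for the 2D Boussinesq system with fractional horizontal viscosity}
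\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 2D Boussinesq system without thermal diffusion is globally regular with the horizontal viscosity $-\pa_1^2$, and also with the isotropic viscosity $(-\Delta)^{1/2}$. In this paper, we prove that the order two of the horizontal viscosity cannot be lowered when smooth forces are allowed. For every $1\le\alpha<2$, we construct on the torus a solution of the system with viscosity $|\pa_1|^\alpha$ which starts from rest, is driven by forces that are $C^\infty$ in space and time, and blows up in finite time. The vorticity is amplified by travelling waves on thin horizontal temperature filaments, with a gain that disappears exactly at $\alpha=2$. The filaments are controlled through their striated regularity.
\end{abstract}
\maketitle

\section{Introduction}

The Boussinesq system describes an incompressible fluid driven by buoyancy. In models of thin geophysical layers, the dissipation is often kept in the horizontal direction only. In this paper, we ask how much horizontal viscosity is needed to keep the solutions regular. We study the following system on $\T^2=(\R/2\pi\mathbb Z)^2$,
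\begin{equation}\label{system}
\left\{
\begin{aligned}
&\pa_tu+u\cdot\nabla u+|\pa_1|^\alpha u=-\nabla p+\theta e_2+F_u,\\
&\pa_t\theta+u\cdot\nabla\theta=F_\theta,\\
&\nabla\cdot u=0,\\
&u(0,x)=u_0(x),\quad\theta(0,x)=\theta_0(x).
\end{aligned}
\right.
\end{equation}
The unknowns are the velocity $u$, the pressure $p$ and the temperature $\theta$. The operator $|\pa_1|^\alpha$ has symbol $|\xi_1|^\alpha$, $e_2=(0,1)$, and $F_u,F_\theta$ are given forces.

With the full viscosity $-\Delta u$, global regularity was proved by Chae \cite{Chae} and by Hou and Li \cite{HL}. This hypothesis was then weakened in two ways. Hmidi, Keraani and Rousset \cite{HKR} lowered the order and showed that $(-\Delta)^{1/2}u$ is enough (see \cite{LWXY} for the present state of the isotropic fractional problem). Danchin and Paicu \cite{DP} removed one direction and proved the global well-posedness of \eqref{system} for $\alpha=2$ in the plane. Larios, Lunasin and Titi \cite{LLT} treated the torus with rougher temperatures. Paicu and Zhu \cite{PZ} proved that the velocity is Lipschitz under weak assumptions on the data, and used this to propagate striated regularity. Other kinds of partial dissipation are studied in \cite{ACSWXY,CW}.

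Fractional horizontal dissipation was considered by Wu, Xu and Ye \cite{WXY}, in order to understand how much of it is necessary. They obtained global regularity when horizontal thermal diffusion is also present. In view of \cite{HKR} and \cite{DP}, one could expect \eqref{system} to be globally regular for $\alpha>1$, or at least for $\alpha$ close to $2$. To our knowledge, no result in either direction was available for $1\le\alpha<2$.

Singularities are known for the inviscid system. Chen and Hou \cite{CH} obtained them from smooth data in the presence of a boundary. In the plane, C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM} obtained them with a force in a local well-posedness class, and Alp\"oge and Buckmaster \cite{AB} with smooth forces in both equations.

The vorticity $\omega\triangleq\pa_1u^2-\pa_2u^1$ of \eqref{system} satisfies
\begin{equation}\label{vorticity}
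\pa_t\omega+u\cdot\nabla\omega+|\pa_1|^\alpha\omega=\pa_1\theta+\operatorname{curl}F_u.
\end{equation}
For $\alpha\ge1$, the viscosity acts in the same direction as the derivative in the source, and it has at least the same order. Our main result shows that this does not prevent blow-up.

\begin{theorem}\label{main}
Let $1\le\alpha<2$. There exist forces $F_u,F_\theta\in C^\infty([0,\infty)\times\T^2)$, compactly supported in time, and a solution $(u,p,\theta)\in C^\infty([0,1)\times\T^2)$ of \eqref{system} with $u_0=0$ and $\theta_0=0$, such that
\begin{equation*}
\lim_{t\to1}\|\nabla\theta(t)\|_{L^\infty}=\infty,\qquad\int_0^1\|\omega(t)\|_{L^\infty}\,dt=\infty.
\end{equation*}
Moreover, $\theta\in L^\infty([0,1);L^\infty)$ and $\omega\in L^\infty([0,1);L^q)$ for every $q<\infty$.
\end{theorem}

\begin{remark}\label{rem-two}
The condition $\alpha<2$ is sharp. For $\alpha=2$ and smooth forces, the estimates of \cite{DP,PZ} show that every smooth solution on $[0,T)$ satisfies $\nabla u\in L^1([0,T);L^\infty)$, so that $\nabla\theta$ stays bounded. We recall the argument at the end of the Appendix.
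\end{remark}

\begin{remark}
As in \cite{AB}, we use forces in both equations. We do not settle the unforced problem. The periodicity in $x_1$ is used in Lemma \ref{enhanced}, and the range $\alpha<1$ is not treated.
\end{remark}

Let us explain the mechanism. Consider a horizontal layer of temperature $\Theta(x_2)$ with amplitude $A$ and very small thickness $d$, which we call a \emph{filament}. Displace it vertically by the travelling wave $d\cos(Kx_1-\nu t)$. If $K$ and $\nu$ are small powers of $1/d$, this only requires a force that is small in a high norm. By \eqref{vorticity}, the wave creates the oscillating vorticity $dK^{1-\alpha}\Theta'\sin(Kx_1-\nu t)$. This is in phase with the vertical velocity, so the mean vorticity receives the source
\begin{equation*}
-\tfrac12\,\nu K^{1-\alpha}d^2\Theta''.
\end{equation*}
The damping of the mean flow by the wave is small as long as $\nu\ll K^{\alpha/2}$. Hence we can produce a horizontal shear of size almost $AK^{1-\alpha/2}$, which is large if $\alpha<2$.

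The viscosity spreads this shear along the whole horizontal line, and tilting the line switches it off. At a point of the line far from the filament, we alternate the large horizontal shear with tiny vertical shears given by the force. The resulting flow is hyperbolic, and it turns a smooth spot of temperature into a much thinner filament. The new filament is curved, so we straighten it with the help of an older one, and then we repeat the process.

The general scheme of adding layers one after another and placing the errors in the force is due to C\'ordoba and Mart\'inez-Zoroa (see \cite{CM,CLM}). Corrections of increasing order are used in \cite{CM,AB} to make the force smooth. The generation of a mean flow by damped waves is classical in geophysics (see \cite{Plumb}). We control each filament by its regularity along a material curve, in the spirit of Chemin \cite{Chemin} and of \cite{PZ}.

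The paper is organized as follows. Section 2 contains the notation and four lemmas. In Section 3, we construct one filament and compute the shear that it produces. In Section 4, we use two filaments to form a third one and prove Theorem \ref{main}. The lemmas of Section 2 are proved in the Appendix.

\section{Preparations}

We fix $1\le\alpha<2$ and set $\cD\triangleq|\pa_1|^\alpha$ and $\sigma\triangleq1-\alpha/2\in(0,\frac12]$. We write $u=\nabla^\perp\psi=(-\pa_2\psi,\pa_1\psi)$ and $\{\psi,g\}\triangleq\nabla^\perp\psi\cdot\nabla g$. The residual of a pair $(\psi,\theta)$ is
\begin{equation*}
\cR(\psi,\theta)\triangleq\big(\pa_t\Delta\psi+\{\psi,\Delta\psi\}+\cD\Delta\psi-\pa_1\theta,\ \ \pa_t\theta+\{\psi,\theta\}\big).
\end{equation*}
Our goal is a singular pair whose residual is smooth up to $t=1$. The $C^j$ norms include time derivatives, except when they appear under a time integral.

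Let $0\le\chi\le1$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let
\begin{equation*}
f(Y)\triangleq\int_0^Y\chi.
\end{equation*}
Let $\kappa$ be a smooth nondecreasing function with $\kappa(t)=0$ for $t\le0$, $\kappa(t)=e^{-1/t}$ for $0<t\le\frac12$ and $\kappa(t)=1$ for $t\ge1$.

Each step of the construction involves an integer $m\ge2$ and a large parameter $P$. \emph{We write $g\lesssim h$ if $g\le CP^Ch$ with $C$ independent of $P$.} The constant $C$ may depend on $\alpha$, on $m$, on the order of the derivatives and on the auxiliary exponents $\eps$ and $N$. A function is called \emph{tame} if it and each of its derivatives are $\lesssim1$ in absolute value.

The first lemma collects standard facts about the fractional heat equation.

\begin{lemma}\label{heat}
The kernel $\cK_t$ of $e^{-t|\pa_x|^\alpha}$ on $\T$ has integral one. For $0<t\le1$ and $|x|\le\pi$, it satisfies
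\begin{equation*}
\cK_t(x)\ge t/C,\qquad|\pa_t^j\pa_x^l\cK_t(x)|\le C(t+|x|)^{-C}.
\end{equation*}
If $V(t,x)$ is real, the evolution defined by $\pa_tz+iVz+|\pa_x|^\alpha z=0$ is a contraction in $L^2$ and in $L^\infty$.
\end{lemma}

The next lemma says that the viscosity is elliptic on an inclined filament.

\begin{lemma}\label{expansion}
Let $\varphi$ be real and tame on $\T$, let $g$ be smooth, and assume that $|\varphi'|\gtrsim1$ on the support of $g$. For $|\lambda|\ge1$ and every $N$,
\begin{equation*}
e^{i\lambda\varphi}|\pa_x|^\alpha(e^{-i\lambda\varphi}g)=|\lambda\varphi'|^\alpha g+\sum_{1\le j<N}|\lambda|^{\alpha-j}Q_jg+r_N.
\end{equation*}
Here the $Q_j$ are differential operators with tame coefficients, which depend on $\lambda$ only through its sign, and $|r_N|\lesssim|\lambda|^{\alpha-N}\|g\|_{C^{N+3}}$. A derivative of $r_N$ in $x$, in $\lambda$, or in a parameter on which $\varphi$ depends tamely, costs at most a factor $|\lambda|$ and a fixed number of derivatives of $g$.
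\end{lemma}

The following enhanced dissipation estimate is used to switch off a shear. Its proof follows the idea of Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ}.

\begin{lemma}\label{enhanced}
Let $M$ be large, and let $v$ be real and continuous with $M\le|v|\le M^{21/20}$ on $[0,T]$. Every solution of $\pa_tz+iv(t)\sin(x)z+|\pa_x|^\alpha z=0$ on $\T$ satisfies
\begin{equation*}
\|z(T)\|_{L^2}\le C\exp(-M^{1/20}T/C)\,\|z(0)\|_{L^2}.
\end{equation*}
\end{lemma}

Finally, consider an arc which is transported by a smooth divergence-free field $u$ during a time at most one, and which remains a graph $x_2=\Gamma(t,x)$. For $t'\le t$, let $\Phi_{t',t}(x)$ be the abscissa at time $t'$ of the point of the arc whose abscissa at time $t$ is $x$. We call $J_{t,t'}\triangleq1/\pa_x\Phi_{t',t}$ the \emph{stretching}. The point of the next lemma is that it requires no upper bound on $J$.

\begin{lemma}\label{graph}
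Let $B\ge2$. Assume that $\int\|u\|_{C^j}dt\le B$ along the arc, that $|\Gamma_x|\le B$ and $J_{t,t'}\ge1/B$ at all times, and that $\|\Gamma_x\|_{C^{j-1}}\le B$ initially. Then $|\pa_x^l\Gamma|\le CB^C$ for $1\le l\le j$.

If $u$ and the initial graph are tame, $|\Gamma_x|\lesssim1$ and $J_{t,t'}\gtrsim1$, then $\Gamma$, $\Phi_{t',t}$ and $\log J_{t,t'}$ are tame functions of $(t,x)$, uniformly in $t'$.
\end{lemma}

\section{The Case of a Single Filament}

In this section, we construct a filament along a given material arc. The first subsection states the result and the second one introduces the function classes. The next two construct an approximate solution, and the last one computes the shear.

\subsection{Statement of the result}
Let $a,b\in[1/P,1/10]$. We define the \emph{cell} $Q$ and the \emph{band} $B$ by
\begin{equation*}
Q\triangleq\{|x_1-a|\le a/10\},\qquad B\triangleq\{|x_2-b|\le b/2\}.
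\end{equation*}
Given a length $1\lesssim L\le a/1000$, we set
\begin{equation*}
\tau\triangleq1/P,\quad\tau_1\triangleq L\tau^6,\quad\gamma_0\triangleq(\tau\tau_1)^{m+10},\quad R\triangleq(\log P)^{11},\quad\Gamma^0(x)\triangleq b+\gamma_0\sin(x-a).
\end{equation*}
The filament is formed during an interval $[t_0,t_1]\subset(0,1-2\tau)$, on which we make the following assumptions.

\begin{itemize}
\item[(H1)] We are given a tame stream function $\psi^B$ on $[t_0,t_1]\times Q$. It vanishes for $t\le t_0+\tau$ and for $t\ge t_1-\tau$.
\item[(H2)] We are given a tame function $\Gamma$ on $[t_0,t_1]\times\T$, with $|\Gamma|\le1$ and $\Gamma=\Gamma^0$ for $t\ge t_1-\tau$. Its graph over an interval $I(t)\subset\{|x-a|\le a/100\}$ is transported by $\nabla^\perp\psi^B$, and $\Gamma_x\gtrsim1$ on $I(t)$.
\item[(H3)] One material point of this arc is marked. If $J_0(t)$ is the value of $J_{t,t_0}$ at this point, then on the whole arc
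\begin{equation*}
1\lesssim J_{t,t'}\lesssim J_0(t)/J_0(t'),\qquad\text{and}\qquad\log J_0(t_1)\ge(\log P)^2.
\end{equation*}
\item[(H4)] Let $x_0$ be the abscissa of the marked point at time $t_1$. There is a tame function $\chi_0$ supported in $I(t_0)$ such that, for $|x-x_0|\le2L$,
\begin{equation*}
\chi_0(\Phi_{t_0,t_1}(x))=1,\qquad|J_{t_1,t_0}(x)/J_0(t_1)-1|\le P^{-3}.
\end{equation*}
\end{itemize}
By Lemma \ref{graph}, $\Phi$ and $\log J$ are tame. For a small constant $c=c(m)>0$, we define the initial thickness $\rho$, the final thickness $d$, the amplitude $A$ and the frequency $K$ by
\begin{equation}\label{parameters}
\rho=d^c,\qquad d=\rho/J_0(t_1),\qquad A=\rho^{m+5},\qquad K=A^{-8/\sigma}.
\end{equation}
We take $c(m+5)\le1/8$. By (H3), every positive power of $d$ is smaller than every negative power of $P$ when $P$ is large.

For $t\ge t_1$, we prescribe the motion of the curve. It is \emph{parked} at $\Gamma=\Gamma^0$, except during finitely many disjoint \emph{cycles} contained in $(t_1+2\tau,1)$. Each cycle has a \emph{strength} $s\in[-1,1]$ and occupies an interval $[t_*-\tau_1,t_*+4\tau+\tau_1]$, on which
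\begin{equation*}
\Gamma(t,x)=b+\gamma(t)\sin(x-a)+\Gamma^1(t,x)-\frac1{2\pi}\int_\T\Gamma^1(t,x')\,dx'.
\end{equation*}
Here
\begin{gather*}
\gamma(t)\triangleq\gamma_0\kappa\Big(\frac{t_*-t}{\tau_1}\Big)+\gamma_0\kappa\Big(\frac{t-t_*-4\tau}{\tau_1}\Big),\qquad
\Gamma^1\triangleq|s|^{1/2}dK^{-\sigma/4}h(t,x)\cos(Kx-\nu t),\\
h(t,x)\triangleq\chi\Big(\frac{2(t-t_*-2\tau)}{\tau}\Big)\chi\Big(\frac{x-x_0}L\Big),\qquad\nu\triangleq\operatorname{sign}(s)K^{\alpha/2-\sigma/4}.
\end{gather*}
Thus the curve is flattened, carries a wave, and is tilted again. Outside the cycles, including for $t\le t_1$, we put $\gamma=\gamma_0$. For $t\ge t_1$, the background flow is the one that produces this motion,
\begin{equation*}
\psi^B=\psi^s\triangleq\chi\big(5(x_2-b)/b\big)\,\pa_x^{-1}\pa_t\Gamma(t,x_1).
\end{equation*}
We set $\psi^s=0$ for $t\le t_1$. It is supported in $B$ and vanishes outside the cycles.

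\begin{prop}\label{filament}
There is $c=c(m)>0$ with the following property. If $P$ is large enough in terms of $m$ and of the constants in the assumptions, then for every choice of cycles there exist $\Psi,\Theta\in C^\infty([0,1]\times\T^2)$, vanishing for $t\le t_0$, such that:
\begin{itemize}
\item[(i)] $\Theta$ is supported in $Q$, and so is $\Psi$ outside the cycles. Both are supported in $B$ for $t\ge t_1$. Their restrictions to $[0,t]$ depend only on the cycles that start before $t$, and they depend continuously in $C^\infty$ on the strengths.
\item[(ii)] We have
\begin{gather}
\|\cR(\psi^B+\Psi,\Theta)-\cR(\psi^B,0)\|_{C^m}+\|\psi^s\|_{C^{m+6}}+\sup_t\|\Delta\Psi(t)\|_{L^m}\le1/P,\label{small}\\
\|\Psi\|_{C^j}+\|\psi^s\|_{C^j}\le Cd^{-C}\quad\text{for every }j,\label{universal}
\end{gather}
where $C$ depends only on $\alpha$, $j$ and $m$. Moreover, $|\Delta\Psi|\le1$ for $t\le t_1$, and $\|\pa_2\Theta(t)\|_{L^\infty}\ge d^{-1/2}$ for $t\ge t_1+2\tau$.
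\item[(iii)] Let $x_*\in\T$ be at distance at least $a/5$ from $a$. There is a number $S\in[d^{-c},d^{-1/4}]$, independent of the cycles, with the following property. In the coordinates
\begin{equation}\label{coordinates}
X=\frac{x_1-x_*}{Sd},\qquad Y=\frac{x_2-\Gamma(t,x_1)}d,
\end{equation}
and on the square $|X|,|Y|\le R$, the flow of $\nabla^\perp(\psi^s+\Psi)$ during a cycle of strength $s$ is
\begin{equation}\label{shear}
(\dot X,\dot Y)=\big(s\mu(t)f(Y),0\big)+E,\qquad\mu\ge0,\quad\int\mu\,dt=1,\quad\int\|E\|_{C^{m+8}}dt\le1/P.
\end{equation}
If $s=1$, the time integral of $|\Delta\Psi|$ at $X=Y=0$ is at least $S/2$.
\end{itemize}
\end{prop}

The difference of residuals in \eqref{small} involves $\psi^B$ only on the support of $(\Psi,\Theta)$, so it is well defined.

\subsection{Classes of striated regularity}
We use the coordinates $x=x_1$, $y=x_2-\Gamma(t,x_1)$, and we regard $y$ as a real variable. The bracket keeps its form and $\pa_1=\pa_x-\Gamma_x\pa_y$. A hat denotes the Fourier transform in $y$, under which $\cD$ becomes
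\begin{equation*}
\cD_\eta\triangleq e^{i\eta\Gamma}|\pa_x|^\alpha e^{-i\eta\Gamma}.
\end{equation*}
For $t\ge t_1$ we keep $I(t)$ and $J_0(t)$ constant. Let $d(t)\triangleq\rho/J_0(t)$, so that $d\lesssim d(t)\lesssim\rho$, and let
\begin{gather*}
r\triangleq d(t)+\gamma(t)\mathbf 1_{x\notin I(t)},\\
\cN\triangleq\big\{(t,x,y):\ |y|\le b/10,\ \text{and }|x-a|\le a/20\text{ if }\gamma(t)\ge\gamma_0/2\big\}.
\end{gather*}

\begin{defin}
The class $\cA$ consists of the smooth functions $g$, supported in $\cN$ and vanishing for $t\le t_0$, such that
\begin{equation}\label{classA}
|\pa_{t,x}^j\pa_y^lg|\lesssim A(|y|+r)^{-l-\eps}\quad\text{for all }j,l\ge0,\ \eps>0.
\end{equation}
The subclass $\cA_\rho$ consists of those supported in $\{x\in I(t),\ |y|\lesssim\rho\}$. The class $\Sigma^k$ consists of the functions $e(t,x,\eta)$, vanishing for $t\le t_0$, such that
\begin{equation*}
|\pa_{t,x}^j\pa_\eta^le|\lesssim A\jp\eta^{-1-k-l+\eps}\jp{r\eta}^{-N}\quad\text{for all }j,l,N\ge0,\ \eps>0.
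\end{equation*}
For a positive weight $w$, the class $w\Sigma^k$ is defined by the same bounds multiplied by $w$.
\end{defin}

We call $e$ \emph{negligible} if it and its derivatives are $\lesssim A\jp\eta^{-N}$ for all $N$. We call an error \emph{admissible} if its $C^m$ norm is $\lesssim A\rho^{-m-3}=\rho^2$. Admissible errors will be left in the force.

\medskip
\noindent\emph{The choice of $c$.} The derivatives of order $j$ of $\Gamma^1$ are $\lesssim dK^j$. Hence, for given $j$ and $\eps$,
\begin{equation}\label{wave}
\|\Gamma^1\|_{C^j}\lesssim d^{1-\eps}
\end{equation}
if $c$ is small. In Lemma \ref{calculus} and in Subsection \ref{second}, we argue as if \eqref{wave} held for all $j$ and $\eps$. This is legitimate because each bound obtained there uses only finitely many instances of \eqref{wave}, and we shall need only a finite list of these bounds, determined by $m$. This fixes $c(m)$. For $t\le t_1+2\tau$, or when all the strengths vanish, we have $\Gamma^1=0$ and all the bounds hold without this convention.

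\begin{lemma}\label{calculus}
\begin{itemize}
\item[(a)] The class $\cA$ is an algebra. It is stable under $\pa_t$, $\pa_x$, $y\pa_y$ and multiplication by tame functions, and $y\cA_\rho\subset\rho\cA_\rho$.
\item[(b)] The Fourier transform maps $y^k\cA$ into $\Sigma^k$. Conversely, for $e\in\Sigma^k$ there is $g\in y^k\cA$ such that $\hat g-e$ is negligible.
\item[(c)] There is a linear operator $\cG$ which maps $y^k\cA$ into $y^{k+2}\cA$ and satisfies
\begin{equation*}
\Delta\cG W-W\in y^{m+6}\cA,\qquad\pa_y^2\cG W-(1+\Gamma_x^2)^{-1}W\in y\cA.
\end{equation*}
\end{itemize}
The constructions in (b) and (c) are linear and act at each fixed time.
\end{lemma}

\begin{proof}
Part (a) follows from the Leibniz rule, since $A\le1$ and $r\lesssim\rho$ on $I(t)$.

For (b), we decompose $\pa_{t,x}^jg$ dyadically in $|y|+r$. If $g\in\cA$, the $l$-th derivative of the Fourier transform of the piece at scale $\lambda\ge r$ is $\lesssim A\lambda^{1+l-\eps}\jp{\lambda\eta}^{-N}$. Summing in $\lambda$ gives $\hat g\in\Sigma^0$, and multiplication by $y^k$ corresponds to $(i\pa_\eta)^k$.

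Conversely, let $\hat F=e\in\Sigma^k$. A dyadic decomposition in $\eta$ shows that $\pa_y^kF$ satisfies \eqref{classA}, that $\pa_{t,x}^j\pa_y^lF$ is $\lesssim A$ for $l<k$, and that $F$ decays rapidly in $y$. By Taylor's formula, $F$ is the sum of its Taylor polynomial of degree $k-1$ at $y=0$ and of $y^kg_1$. The function $g_1$ satisfies \eqref{classA}, because $\lambda|y|+r\ge\lambda(|y|+r)$ for $0\le\lambda\le1$. We take $g=\zeta y^kg_1$, where
\begin{equation*}
\zeta\triangleq\chi(20y/b)\Big[1-\big(1-\chi(40(x-a)/a)\big)\big(1-\chi(4\gamma(t)/\gamma_0)\big)\Big].
\end{equation*}
This tame cutoff is supported in $\cN$, and $|y|+r\gtrsim1$ wherever $\zeta\ne1$. Hence $\hat g-e$ is negligible.

For (c), let $\cG_0W\triangleq\chi(20y/b)(1+\Gamma_x^2)^{-1}\int_0^y(y-y')W(y')\,dy'$. As above, $\cG_0$ maps $y^k\cA$ into $y^{k+2}\cA$. Since
\begin{equation*}
\Delta=(1+\Gamma_x^2)\pa_y^2-2\Gamma_x\pa_x\pa_y-\Gamma_{xx}\pa_y+\pa_x^2,
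\end{equation*}
the operator $1-\Delta\cG_0$ maps $y^k\cA$ into $y^{k+1}\cA$. We take $\cG=\cG_0\sum_{j=0}^{m+5}(1-\Delta\cG_0)^j$.
\end{proof}

We look for $W\in\cA$ and $\Theta\in\cA_\rho$, and we set $\Psi=\cG W\in y^2\cA$. Write the material derivative of the background flow as $\pa_t+U\pa_x+V\pa_y$. On $\cN$, the field $(U,V)$ is tame and divergence-free, and it vanishes for $t\ge t_1$. By (H2), $V(t,x,0)=0$ for $x\in I(t)$. By Lemma \ref{calculus}(c), the difference of residuals in \eqref{small} is, up to an admissible error,
\begin{equation}\label{errors}
\begin{aligned}
E_1&\triangleq(\pa_t+\cD)W-\pa_1\Theta+(U\pa_x+V\pa_y)W+\{\Psi,W\}+\{\Psi,\Delta\psi^B\},\\
E_2&\triangleq(\pa_t+U\pa_x+V\pa_y)\Theta+\{\Psi,\Theta\}.
\end{aligned}
\end{equation}
The striated regularity gives a gain in the nonlinear terms. Indeed, by Lemma \ref{calculus}(a),
\begin{equation}\label{bracket}
\{y^{k+2}\cA,\ y^l\cA\}\subset y^{k+l+1}\cA.
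\end{equation}

\subsection{Estimates during the formation}
Let $\kappa_1(t)\triangleq\kappa((t-t_1)/\tau)$. The main part of the temperature is
\begin{equation}\label{seed}
\Theta^\flat\triangleq A\,\kappa\Big(\frac{t-t_0}\tau\Big)\chi_0(\Phi_{t_0,t}(x))\,\Theta_*\Big(\frac{J_{t,t_0}(x)\,y}\rho\Big),\qquad\Theta_*(Y)\triangleq\chi(Y/R)\int_0^Yf.
\end{equation}

\begin{lemma}\label{formation}
There exist $\Theta_0\in\Theta^\flat+\rho\cA_\rho$ and $W^\flat\in\cA$, independent of the cycles, such that $\pa_t\Theta_0=W^\flat=0$ for $t\ge t_1+\tau$. For $(W,\Theta)=(W^\flat,\Theta_0)$, both $E_1+\kappa_1\pa_1\Theta_0$ and $E_2$ are admissible.
\end{lemma}

\begin{proof}
We first solve two linear problems. Let $\bar u\triangleq U(t,x,0)$ and $\cT\triangleq\pa_t+\bar u\pa_x-\bar u_xy\pa_y$. For $g\in\cA_\rho$,
\begin{equation*}
\cT^{-1}g=\int_{t_0}^tg\big(t',\Phi_{t',t}(x),J_{t,t'}(x)y\big)\,dt'
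\end{equation*}
belongs to $\cA_\rho$. Indeed, by (H3),
\begin{equation*}
J_{t,t'}^l\big(J_{t,t'}|y|+d(t')\big)^{-l-\eps}\lesssim(|y|+d(t))^{-l-\eps},
\end{equation*}
and derivatives of the integrand in $(t,x)$ produce only tame multiples of $\pa_xg$ and $y\pa_yg$. The function $\cT\Theta^\flat$ is supported in $t\le t_0+\tau$, where $J=1$. It is therefore admissible and lies in $\cA_\rho$, so that $\Theta^\flat\in\cA_\rho$. Since $U=\bar u+O(y)$ and $V=-\bar u_xy+O(y^2)$ over $I(t)$, we also have
\begin{equation}\label{transport}
(\pa_t+U\pa_x+V\pa_y-\cT)\cA_\rho\subset y\cA_\rho\subset\rho\cA_\rho.
\end{equation}

Next let $\hat e\in\jp\eta^\alpha\Sigma^0$ be supported in $t\le t_1+\tau$, where $\gamma=\gamma_0\gtrsim1$. Let $\chi_I(t,x)$ be a tame cutoff, equal to $1$ on $I(t)$, such that $\Gamma_x\gtrsim1$ on its support. By Lemma \ref{calculus}(b), there is $W'\in\cA$ whose Fourier transform is, up to a negligible term,
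\begin{equation}\label{elliptic}
(1-\chi(\rho\eta))\,\chi_I\,|\eta\Gamma_x|^{-\alpha}\hat e.
\end{equation}
The term $\chi(\rho\eta)\hat e$ gives an admissible error, and $(1-\chi_I)\hat e$ is negligible because $r\gtrsim1$ outside $I(t)$. Since $|\eta|\ge1/\rho$ on the support of \eqref{elliptic}, Lemma \ref{expansion} shows that $\cD W'-e$ is the sum of an admissible error and of a function with Fourier transform in $\rho\jp\eta^\alpha\Sigma^0$.

Every element of $\cA$ has such a decomposition too: we split it at the frequency $1/\rho$ and use $\alpha\ge1$. This applies to $\pa_tW'$, to the brackets in $E_1$, and to $(U\pa_x+V\pa_y)W'$. The last function is in $\cA$ because $V(t,x,0)$ vanishes on $I(t)$, while $r\gtrsim1$ outside $I(t)$.

We now iterate on the system \eqref{errors} in which $\pa_1\Theta$ is replaced by $(1-\kappa_1)\pa_1\Theta$. Suppose that, up to admissible terms, its errors $(e_1,e_2)$ are supported in $t\le t_1+\tau$ and satisfy
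\begin{equation*}
\hat e_1\in\rho^k\jp\eta^\alpha\Sigma^0,\qquad e_2\in\rho^{\max(k,1)}\cA_\rho.
\end{equation*}
This holds with $k=0$ for $(W,\Theta)=(0,\Theta^\flat)$. We add $\Theta'=-\cT^{-1}e_2$ to $\Theta$, and we add to $W$ the function $W'\in\rho^k\cA$ associated with $e=-e_1+(1-\kappa_1)\pa_1\Theta'$. By \eqref{bracket}, \eqref{transport} and the previous paragraph, the new errors have the same properties with $k+1$ in place of $k$. They are admissible as soon as $\rho^kd^{-m-3}\le1$, which happens after a number of steps depending only on $m$.
\end{proof}

\subsection{Estimates during the cycles}\label{second}
When the filament is horizontal, the viscosity is no longer elliptic and the vorticity spreads along the curve. We first note that tilting the curve removes this vorticity.

Let $0<\eps<\frac12$ and $|\eta|\ge P^C$, with $C$ large. At the end of a cycle, consider the interval on which $\gamma|\eta|$ increases from $|\eta|^\eps$ to $2|\eta|^\eps$. By the choice of $\kappa$, its length is at least $\tau_1/(2\log^2|\eta|)$, and on this interval
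\begin{equation*}
|\eta|^\eps\le|\eta|\gamma'\le2\tau_1^{-1}|\eta|^\eps\log^2|\eta|\le|\eta|^{21\eps/20}.
\end{equation*}
We apply Lemma \ref{enhanced} to $z=e^{-i\eta\Gamma}w$, and we obtain the following statement.
\begin{equation}\label{decay}
\begin{gathered}
\text{If }(\pa_t+\cD_\eta)w=0\text{ on this interval, then }\|w\|_{L^2_x}\text{ is multiplied}\\
\text{by a factor }\lesssim\jp\eta^{-N}\text{ across it, for every }N.
\end{gathered}
\end{equation}
For $|\eta|\le P^C$, such a bound holds trivially on any interval.

\begin{lemma}\label{linear}
Let $e\in\jp{\gamma\eta}^\alpha\Sigma^k$ vanish for $t\le t_1$. The solution of $(\pa_t+\cD_\eta)w=e$ that vanishes for $t\le t_1$ belongs to $\Sigma^k$.
\end{lemma}

\begin{proof}
With $\varphi=\eta(\Gamma-b)$, the function $z=e^{-i\varphi}w$ solves
\begin{equation*}
\pa_tz+i\varphi_tz+|\pa_x|^\alpha z=e^{-i\varphi}e.
\end{equation*}
We differentiate this equation in $x$ and $\eta$, use the $L^2$ contraction and Sobolev embedding, and recover the time derivatives from the equation. This gives the following basic estimate. If the derivatives of $\varphi$ with respect to $\pa_t$, $\pa_x$ and $\jp\eta\pa_\eta$ are $\lesssim\Lambda$ on a time interval, with $\Lambda\ge1$, then the bounds for $j$ such derivatives pass from $e$ to the solution with zero initial value, with the loss of a factor $\Lambda^{C(j)}$ and of finitely many derivatives.

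We may always take $\Lambda=\jp\eta$. Hence errors of size $\jp\eta^{-N}$ with $N$ large can be ignored, and the range $|\eta|\le P^C$ is settled. Fix a small $\eps>0$. If $d|\eta|\ge|\eta|^\eps$, then $e$ is negligible, and so is $w$. We may thus assume that $|\eta|\ge P^C$ and $d|\eta|\le|\eta|^\eps$.

By the choice of $\kappa$, we have $|\gamma^{(j)}|\lesssim\gamma^{1-\eps'}$ for every $\eps'>0$. Multiplication by $\chi(\gamma|\eta|^{1-\eps})$ therefore preserves our classes. We split
\begin{equation*}
e=e_1+e_2+e_3,\qquad e_1\triangleq\chi(2(x-a))\big(1-\chi(\gamma|\eta|^{1-\eps})\big)e,\qquad e_2\triangleq\chi(\gamma|\eta|^{1-\eps})e.
\end{equation*}
On the support of $e_3$ we have $x\notin I$ and $r|\eta|\ge|\eta|^\eps$, so $e_3$ is negligible.

On the support of $e_1$ we have $\Gamma^1=0$ and $\gamma|\eta|\ge|\eta|^\eps$. We apply Lemma \ref{expansion} with $\lambda=\gamma\eta$ and the phase $\sin(x-a)$. The function $|\gamma\eta\cos(x-a)|^{-\alpha}e_1\in\Sigma^k$ solves the equation with source $e_1$, up to two errors. The first one has the support of $e_1$ and is smaller by a factor $(\gamma|\eta|)^{-1}\le|\eta|^{-\eps}$. The second one is $O(|\eta|^{-N})$ with $N$ as large as we wish. After finitely many repetitions, we obtain an element of $\Sigma^k$ which solves the equation up to $O(|\eta|^{-N})$.

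For $e_2$, we work on each time interval on which $\gamma|\eta|\le2|\eta|^{2\eps}$. By \eqref{wave}, we may take $\Lambda=|\eta|^{3\eps}$ there. Let $w_2$ be the solution on this interval with source $e_2$ and zero initial value. Since $r|\eta|\le3|\eta|^{2\eps}$, it satisfies any prescribed finite list of the bounds of $\Sigma^k$ with an extra factor $|\eta|^{C\eps}$, where $C$ does not depend on $\eps$.

We extend $\chi(\gamma|\eta|^{1-2\eps})w_2$ by zero. The cutoff makes no error at the beginning of the interval, where $w_2=0$. At the end, the source vanishes as soon as $\gamma|\eta|\ge2|\eta|^\eps$. By \eqref{decay} with $3\eps/2$ in place of $\eps$, we have $\|w_2\|_{L^2}\lesssim A|\eta|^{-N}$ before the cutoff begins. The same holds for the derivatives of $w_2$, by interpolation with the basic estimate. So this error can be ignored. Since $\eps$ is arbitrary, $w\in\Sigma^k$.
\end{proof}

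We now remove the error $-\kappa_1\pa_1\Theta_0$ left by Lemma \ref{formation}. By \eqref{wave} and the factor $\jp{d\eta}^{-N}$ in the definition of $\Sigma^k$,
\begin{equation}\label{source}
(\pa_x-i\eta\Gamma_x)\Sigma^k\subset\jp{\gamma\eta}\Sigma^k\subset\jp{\gamma\eta}^\alpha\Sigma^k.
\end{equation}
Suppose that, up to admissible terms, the errors \eqref{errors} are $(e_1,e_2)$, that they vanish for $t\le t_1$, and that
\begin{equation*}
\hat e_1\in\jp{\gamma\eta}^\alpha\Sigma^k,\qquad e_2\in y^k\cA_\rho.
\end{equation*}
This holds for $k=0$, with $e_2=0$. We add $\Theta'=-\int_{t_1}^te_2\in y^k\cA_\rho$ to $\Theta$. By \eqref{source}, Lemma \ref{linear} and Lemma \ref{calculus}(b), there is $W_k\in y^k\cA$ such that $(\pa_t+\cD)W_k=-e_1+\pa_1\Theta'$ up to an admissible error. We add $W_k$ to $W$. Since $U=V=0$ for $t\ge t_1$, the new errors are brackets, and they have the same properties with $k+1$ in place of $k$ by \eqref{bracket}. They are admissible when $k=m+3$.

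We have thus found $W$ and $\Theta$ for which $E_1$ and $E_2$ are admissible, with
\begin{equation}\label{structure}
W\in W^\flat+W_0+y\cA,\qquad\Theta\in\Theta_0+y\cA_\rho.
\end{equation}
Up to a negligible term, $\widehat W_0$ is the solution $w$ of
\begin{equation}\label{leading}
(\pa_t+\cD_\eta)w=\kappa_1(\pa_x-i\eta\Gamma_x)\widehat\Theta_0,\qquad w=0\quad\text{for }t\le t_1.
\end{equation}

\subsection{The shear produced by a cycle}
We write $O(\cM)$ for a quantity that is $\lesssim A\jp\eta^{-1+\eps}\jp{d\eta}^{-N}$ for all $\eps$ and $N$. The next lemma contains the amplification mechanism. It holds for all $\eps$ and $N$, with $c$ fixed.

\begin{lemma}\label{pump}
Consider a cycle of strength $s$. We have $w=O(\cM)$ on $[t_*-\tau_1,t_*]$. If $x=x_*$ and $t_*\le t\le t_*+4\tau$, or if $x\in\T$ and $t=t_*+4\tau$, then
\begin{equation}\label{pumpformula}
w(t,x,\eta)=\frac s2K^{\sigma/4}(d\eta)^2\int_{t_*}^t\!\int_\T\cK_{t-t'}(x-x')\,h^2(t',x')\,\widehat\Theta_0(x',\eta)\,dx'dt'+O(\cM).
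\end{equation}
\end{lemma}

\begin{proof}
Let $w^0$ be the solution of \eqref{leading} when all the strengths are zero. By Lemma \ref{linear}, $w^0=O(\cM)$. The difference $w-w^0$ is $\lesssim A\jp\eta^C$ in $H^1_x$, and it solves the homogeneous equation whenever the wave is absent. We apply \eqref{decay} at the end of the previous cycle, if there is one, and interpolate. This gives $|w-w^0|\lesssim A\jp\eta^{-N}$ on $[t_*-\tau_1,t_*]$, which proves the first claim.

On $[t_*,t_*+4\tau]$ we have $\gamma=0$. We may assume $s\ne0$, and we set
\begin{equation*}
\varphi\triangleq\eta\Gamma^1=\varphi_0h\cos(Kx-\nu t),\qquad\varphi_0\triangleq|s|^{1/2}d\eta K^{-\sigma/4}.
\end{equation*}
Powers of $\jp{d\eta}$ are absorbed in $O(\cM)$, so we may treat $\varphi_0$ as $O(K^{-\sigma/4})$ in the error terms. The function $z=e^{-i\varphi}w$ solves
\begin{equation}\label{zeq}
\pa_tz+|\pa_x|^\alpha z=\pa_x(e^{-i\varphi}\widehat\Theta_0)-i\varphi_tz.
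\end{equation}
The norm of $\pa_x((e^{-i\varphi}-1)\widehat\Theta_0)$ in $\dot H^{-\alpha/2}$ is $K^{-\sigma/4}K^{\sigma}O(\cM)$, by interpolation between $L^2$ and $H^1$. The energy estimate therefore gives
\begin{equation}\label{energy}
\|z(t)\|_{L^2}=K^{3\sigma/4}O(\cM).
\end{equation}

Let $(t,x)$ be as in the statement, so that $z(t,x)=w(t,x)$. By Lemma \ref{heat}, the function $\cK\triangleq\cK_{t-t'}(x-x')$ is tame in $(t',x')$ on the support of $h$. We use Duhamel's formula and integrate by parts in the term $\pa_x((e^{-i\varphi}-1)\widehat\Theta_0)$. This gives
\begin{equation}\label{duhamel}
w(t,x)=-i\iint\cK\varphi_tz+O(\cM).
\end{equation}
Here and below, derivatives under the integrals are taken in the variables of integration.

Let $q\triangleq K^{-\alpha}\cK\varphi_t$. The function $\cK\varphi_t$ is $\varphi_0\nu$ times a sum of tame multiples of $e^{\pm i(Kx'-\nu t')}$. Hence, by Taylor's formula for the symbol at $\pm K$,
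\begin{equation*}
\big\||\pa_x|^\alpha q-\cK\varphi_t\big\|_{L^2}\lesssim|\varphi_0\nu|K^{-1}.
\end{equation*}
We move $|\pa_x|^\alpha$ onto $z$, use \eqref{zeq}, and integrate by parts in time. We obtain
\begin{equation*}
\Big|\iint\cK\varphi_tz-\iint q\,\pa_x(e^{-i\varphi}\widehat\Theta_0)\Big|
\lesssim\jp{d\eta}^2K^{-\sigma/4}\big(|\nu|K^{-1}+\nu^2K^{-\alpha}\big)\sup_t\|z\|_{L^2}.
\end{equation*}
Since $|\nu|K^{-1}=K^{-5\sigma/4}$ and $\nu^2K^{-\alpha}=K^{-\sigma/2}$, the right hand side is $O(\cM)$ by \eqref{energy}.

In the remaining integral, the terms in which a derivative falls on $h$ or on $\widehat\Theta_0$ are $O(\cM)$, because $\alpha\ge1$ and $|\nu|\le K^\alpha$. The main term is
\begin{equation*}
i\varphi_0^2\nu K^{1-\alpha}\iint\cK h^2\sin^2(Kx'-\nu t')\,e^{-i\varphi}\widehat\Theta_0,\qquad\varphi_0^2\nu K^{1-\alpha}=s(d\eta)^2K^{\sigma/4}.
\end{equation*}
Replacing $e^{-i\varphi}$ by $1$ costs $O(\cM)$. After an integration by parts in $x'$, so does replacing $\sin^2$ by $\frac12$. Inserting the result into \eqref{duhamel} proves \eqref{pumpformula}.
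\end{proof}

\begin{proof}[Proof of Proposition \ref{filament}]
We first prove (iii). Let
\begin{equation*}
\mu_0(t)\triangleq\frac12\int_{t_*}^t\!\int_\T\cK_{t-t'}(x_*-x')h^2\,dx'dt'\quad\text{on }[t_*,t_*+4\tau],
\end{equation*}
and $\mu_0=0$ elsewhere. By Lemma \ref{heat}, $L\tau^3/C\le\int\mu_0\le1$. We set $\mu\triangleq\mu_0/\int\mu_0$ and $S\triangleq A^{-1}\int\mu_0$, so that $d^{-c}\le S\le d^{-1/4}$.

In the next three formulas, the errors are measured in $C^{m+8}$ with respect to $Y=y/d$, and the constants are independent of $P$. By (H4) and Lemma \ref{formation}, on the support of $h$ we have
\begin{equation*}
d^2\pa_y^2\Theta_0=A\Theta_*''(Y)+O(AP^{-2}).
\end{equation*}
A term $O(\cM)$ has an inverse Fourier transform of size $\lesssim Ad^{-\eps}$ in this norm, which is at most $1$ for small $\eps$. Recall that $K^{\sigma/4}=A^{-2}$ and that $\Theta_*''=\chi$ for $|Y|\le R$. Hence, for $|Y|\le R$ and $t_*-\tau_1\le t\le t_*+4\tau$, Lemma \ref{pump} gives
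\begin{equation}\label{W0}
W_0(t,x_*,dY)=-sS\mu(t)\big(\chi(Y)+O(P^{-2})\big)+O(1).
\end{equation}
In the last part of the cycle, $w-w^0$ solves the homogeneous equation, so its $L^\infty_x$ norm does not increase. We use \eqref{pumpformula} at $t=t_*+4\tau$, where the main part of $\widehat\Theta_0$ is bounded by $CAdR^C\jp{d\eta}^{-N}$. This gives
\begin{equation*}
W_0(t,x_*,dY)=O(P/A).
\end{equation*}
This part lasts a time $\tau_1$, and $\tau_1P/A\le CP^{-2}S$.

In the coordinates \eqref{coordinates}, the flow is $\dot X=-\Psi_y/(Sd)$, $\dot Y=\Psi_x/d$. We use \eqref{structure}, Lemma \ref{calculus}(c) and the bounds \eqref{classA} with $\eps=1/10$. They show that the following quantities are $O(d^{1/2})$ in $C^{m+8}$ on the square: $\dot Y$, the variation of $\dot X$ in $X$, and the contribution to $\dot X$ of the terms of $\pa_y^2\Psi$ that lie in $y\cA$. Up to these errors,
\begin{equation*}
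\dot X=-\frac{1}{S(1+\Gamma_x^2(t,x_*))}\int_0^YW_0(t,x_*,dY')\,dY'.
\end{equation*}
Since $\Gamma_x(t,x_*)=0$ on the support of $\mu$ and $RP^{-2}\ll1/P$, we obtain \eqref{shear}. The last assertion of (iii) follows from \eqref{W0}.

Next we prove (ii). An admissible error is much smaller than $1/P$. So is $\|\psi^s\|_{C^{m+6}}$, by \eqref{wave} and the choice of $\gamma_0$. The $L^m$ bound follows from $|\Delta\Psi|\lesssim A|y|^{-1/(2m)}$. For $t\le t_1$, we have $|\Delta\Psi|\lesssim Ad^{-\eps}$ for every $\eps$. For $t\ge t_1+\tau$, at the point $x=x_0$, $y=d$, we have $\pa_y\Theta=(1+o(1))A/d$ by \eqref{seed} and \eqref{structure}. The bound \eqref{universal} for $\psi^s$ is immediate, since $P$, $K$ and $1/\tau_1$ are at most $1/d$.

To obtain \eqref{universal} for $\Psi$, we convolve $\Psi$ and $\Theta$ in $(t,x_1,x_2)$ with a fixed mollifier at scale $d^{100m}$, which uses only past times. Before this operation, their $C^{m+10}$ norms are $\lesssim d^{-m-11}$. All the inequalities above hold with room to spare, so they are preserved. Since $|\Psi|\le1$, the mollified function satisfies \eqref{universal} with constants that do not depend on those in (H1)--(H4).

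Finally, the support properties in (i) follow from the definitions of $\cN$ and $\cA_\rho$. Every operation above acts at fixed time or forward in time, and $\Gamma^1$ is continuous in $s$. This gives the remaining assertions of (i).
\end{proof}

\begin{remark}\label{start}
We can also insert a filament directly. Take $\psi^B=0$, $\Gamma=\Gamma^0$ and a fixed interval $I$ on $[t_0,t_1]$. Put $d(t)\equiv d\triangleq\exp(-(\log P)^2)$ and $\rho=d^c$, and replace the last factor in \eqref{seed} by $\Theta_*(y/d)$. The proof is unchanged, except that the smooth error $\cT\Theta^\flat$ is no longer small. All the conclusions hold, apart from the bound on the first term of \eqref{small}.
\end{remark}

\section{The Cascade of Filaments}

In this section, we construct a filament for each $n\ge n_0$, where $n_0$ is large. Its parameters carry the index $n$ and are given by
\begin{equation*}
a_n=2^{-n},\qquad b_n=e^{-n^2},\qquad t_0=T_n\triangleq1-2^{-n},\qquad t_1=T_n+2^{-n-2}.
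\end{equation*}
The cells $Q_n$ are pairwise disjoint, and so are the bands $B_n$. We take $P_{n_0}=e^{n_0^3}$ and $P_{n+1}=1/d_n$, and we shall maintain
\begin{equation}\label{growth}
(\log P_n)^2\le\log(1/d_n)\le6(\log P_n)^2.
\end{equation}
In particular, $P_n\ge e^{n^3}$. The orders satisfy $m_n\le m_{n+1}\le m_n+1$ and will be chosen at the end.

The first two filaments are given by Remark \ref{start}. For $n\ge n_0+2$, filament $n$ is formed in its cell by cycles of the filaments $n-1$ and $n-2$, to which we apply Proposition \ref{filament}(iii) with $x_*=a_n$. Only one filament runs a cycle at any time. By Proposition \ref{filament}(i), new cycles do not change the past.

We also use \emph{vertical shears}, at times when all the older filaments are parked. The vertical shear by a function $H(x_1)$, starting at time $t'$ and with duration $\tau'$, has the stream function
\begin{equation}\label{vertical}
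\frac1{\tau'}\kappa'\Big(\frac{t-t'}{\tau'}\Big)\chi\Big(\frac{40(x_1-a_n)}{a_n}\Big)\int_{a_n}^{x_1}H.
\end{equation}
It is supported in $Q_n$, and it moves $x_2$ to $x_2+H(x_1)$ for $|x_1-a_n|\le a_n/40$. Its nonlinear term vanishes. With $m=m_n$, its residual and its vorticity are therefore bounded in $C^m$ by
\begin{equation}\label{cost}
C(2^n/\tau')^{m+6}\|H\|_{C^{m+3}(Q_n)}.
\end{equation}
We denote by $\psi^v_n$ the sum of the shears used for filament $n$.

In the next two subsections, we set
\begin{equation*}
M\triangleq m_n+3,\qquad N_1\triangleq\lceil2(\log P_n)^2\rceil,\qquad p_*\triangleq\frac{\sqrt5-1}2,\qquad\lambda\triangleq p_*+2.
\end{equation*}
All constants depend only on $\alpha$ and on an upper bound for $m_n$, and $n$ is large in terms of this bound. By \eqref{growth}, $N_1\le(\log P_{n-1})^5$, and $N_1$ is also bounded by a power of $\log P_{n-2}$.

\subsection{Estimates for the stretching}
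We work in the coordinates \eqref{coordinates} of filament $n-1$, and we put $\delta=1/P_{n-1}$. At time $T_n$, we consider the material arcs
\begin{equation*}
\cC_j\triangleq\{Y=p_*X,\ |X|\le j\},\qquad j=1,2,3,
\end{equation*}
and we mark the origin. Nothing moves until $T_n+1/P_n$. Then we perform $N_1$ \emph{rounds}. If $(X_0,Y_0)$ is the current position of the marked point, a round consists of the vertical shear
\begin{equation*}
Y\mapsto Y-Y_0+X-X_0,
\end{equation*}
with duration $\delta$, followed by a cycle of strength $1$.

By \eqref{shear}, at every time of the cycle, its flow map is $O(\delta)$-close in $C^{M+1}$ to the map $(X,Y)\mapsto(X+\beta f(Y),Y)$ for some $\beta\in[0,1]$. Since $|f|\le2$, the arc $\cC_3$ stays in $\{|X|\le CN_1,\ |Y|\le CN_1^2\}$. This set lies well inside the square on which \eqref{shear} holds.

A round acts on a tangent vector $(\xi,\upsilon)$ first by $\upsilon\mapsto\upsilon+\xi$, and then by
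\begin{equation*}
(\xi,\upsilon)\mapsto(\xi+\beta\chi(Y)\upsilon,\upsilon)+O(\delta)(|\xi|+|\upsilon|).
\end{equation*}
Here $0\le\chi\le1$ and $\delta N_1^C\ll1$. By induction, the slope $\upsilon/\xi$ stays in $[1/3,CN_1]$, and each round multiplies $\xi$ by at least $1-C\delta N_1$. So the arc remains a graph $Y=g(X)$. Up to a factor $1+C\delta N_1$, the matrix of a round is dominated on these vectors by
\begin{equation}\label{matrix}
\begin{pmatrix}2&1\\1&1\end{pmatrix},
\end{equation}
whose largest eigenvalue is $\lambda$, with eigenvector $(1,p_*)$. At the marked point we have $\chi=1$, so the matrix equals \eqref{matrix} up to $O(\delta)$. If $k$ rounds end between the times $t'$ and $t$, we deduce that
\begin{equation}\label{stretch}
1/C\le J_{t,t'}\le CN_1\lambda^k,\qquad\lambda^k/C\le J_0(t)/J_0(t')\le C\lambda^k.
\end{equation}
The first part of Lemma \ref{graph}, applied in the coordinates $(X,Y)$, now gives
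\begin{equation}\label{derivatives}
|g^{(j)}|\le N_1^C,\qquad1\le j\le M+1.
\end{equation}

\subsection{Straightening the arc}
The arc has been stretched enough, but it is curved at the scale $d_{n-1}$, where a small smooth force cannot straighten it. We use filament $n-2$ to make it longer and flatter. In this subsection, $\delta=1/P_{n-2}$.

\medskip
\noindent\emph{Step 1. Flattening.}
We apply the vertical shear $H=\Gamma^0_{n-2}-\Gamma^0_{n-1}$ with duration $2^{-n}/100$, and we pass to the coordinates \eqref{coordinates} of filament $n-2$. The variable $X$ is multiplied by
\begin{equation*}
\ell\triangleq\frac{S_{n-1}d_{n-1}}{S_{n-2}d_{n-2}}\in[d_{n-1},d_{n-1}^{1/2}].
\end{equation*}
The arc now has width at most $CN_1\ell$. By \eqref{derivatives} and \eqref{growth}, its graph satisfies
\begin{equation*}
|g^{(j)}|\le N_1^C\,\frac{S_{n-2}}{S_{n-1}}\,\ell^{1-j}\le\delta\ell^{1-j},\qquad1\le j\le M+1.
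\end{equation*}
We add $p_*X$ to $g$ by a vertical shear with duration $\delta$, and we perform rounds with filament $n-2$. Let $\ell_i\triangleq\min(1,\lambda^{i(1+1/M)}\ell)$. We stop at the first $i$ for which $\ell_i=1$, so that $i\le2\log P_n$. We claim that after $i$ rounds,
\begin{equation}\label{flat}
|g'-p_*|\le\delta^{1/2},\qquad|g^{(j)}|\le\delta^{1/2}\ell_i^{1-j}\quad(2\le j\le M+1).
\end{equation}

As long as \eqref{flat} holds, each round stretches the arc everywhere by $\lambda+O(\delta^{1/2})$. Its width is therefore at most
\begin{equation}\label{width}
CN_1\lambda^i\ell\le CN_1\ell^{1/(M+1)}\le d_{n-1}^{1/(3M+3)}.
\end{equation}
So the arc stays in the region where $f(Y)=Y$, and a round is $O(\delta)$-close in $C^{M+1}$ to an affine map with matrix \eqref{matrix}. This map contracts $g'-p_*$ by a factor close to $\lambda^{-2}$.

For $j\ge2$, the chain rule expresses the new $j$-th derivative as a sum of three kinds of terms. The first one is $(\lambda+O(\delta^{1/2}))^{-j-1}g^{(j)}$. Those of the second kind contain at least two factors $g^{(j_k)}$ with $j_k\ge2$ and $\sum(j_k-1)\le j-1$. Those of the third kind contain a derivative of order at least two of the map. The last two kinds are $O(\delta\ell_i^{1-j})$, so the new derivative is at most $\delta^{1/2}\lambda^{-j}\ell_i^{1-j}$. Since $(j-1)(1+1/M)\le j$, this proves \eqref{flat} by induction.

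\medskip
\noindent\emph{Step 2. Cancellation of a jet.}
The functions $f'',\dots,f^{(M)}$ are linearly independent on $[1,2]$. Otherwise $f''$ would solve a linear differential equation with constant coefficients and vanish to infinite order at $1$, without being zero. Hence there are points $Y_2,\dots,Y_M\in[1,2]$ such that the matrix $\mathbf F\triangleq(f^{(j)}(Y_k))_{2\le j,k\le M}$ is invertible.

For $k=2,\dots,M$, we translate the marked point to the height $Y_k$ by a vertical shear with duration $\delta$, and we run a cycle of strength $s_k$, with $|s_k|\le\delta^{1/4}$. Write the arc as $X=\tilde g(Y)$. By \eqref{shear}, this cycle replaces $\tilde g$ by $\tilde g+s_kf$, up to errors $O(\delta)$ in the derivatives of order at most $M+1$ at each material point. By \eqref{flat}, the final vector $(\tilde g^{(j)})_{2\le j\le M}$ at the marked point is
\begin{equation*}
\mathbf g(\mathbf s)=\mathbf F\mathbf s+O(\delta^{1/2}),\qquad\mathbf s=(s_2,\dots,s_M).
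\end{equation*}
It is continuous in $\mathbf s$. The map $\mathbf s\mapsto\mathbf s-\mathbf F^{-1}\mathbf g(\mathbf s)$ sends the cube $[-\delta^{1/4},\delta^{1/4}]^{M-1}$ into itself. By Brouwer's theorem, we can choose $\mathbf s$ so that $\mathbf g(\mathbf s)=0$. Then $g'',\dots,g^{(M)}$ vanish at the marked point, and $|g^{(M+1)}|\le1$. The slope stays close to $p_*$ during this step, and \eqref{stretch} remains true.

\medskip
\noindent\emph{Step 3. The last shear.}
In the original variables, the arc $\cC_3$ is now the graph of
\begin{equation*}
\Gamma^0_{n-2}+g_1+g_2.
\end{equation*}
Here $g_1$ is affine, with coefficients $O(d_{n-2}+1/S_{n-2})$. The function $g_2$ and its first $M$ derivatives vanish at the marked point, and $|g_2^{(M+1)}|\le d_{n-2}^{-M}$.

Let $\ell_*$ be the width of $\cC_3$ in the variable $x_1$. It is bounded by the right hand side of \eqref{width}. The abscissas of the endpoints of $\cC_2$ and $\cC_3$ are separated by at least $\ell_*/(CN_1)$. Indeed, such a ratio held after the first $N_1$ rounds by \eqref{stretch}, and the later stretching is uniform up to a constant. We can therefore choose a cutoff $\chi_1$ at the scale $\ell_*/(CN_1)$, equal to $1$ on the projection of $\cC_2$ and supported in that of $\cC_3$. By Taylor's formula and \eqref{growth},
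\begin{equation*}
\|\chi_1g_2\|_{C^M}\le N_1^C\,d_{n-2}^{-M}\,\ell_*\le d_{n-2}.
\end{equation*}
We finish with the vertical shear
\begin{equation}\label{last}
H=\Gamma^0_n-\Gamma^0_{n-2}-g_1-\chi_1g_2,
\end{equation}
with duration $2^{-n}/100$. It places $\cC_2$ exactly on the graph of $\Gamma^0_n$. The length $L$ that enters the definition of $\Gamma^0_n$ is chosen in the next proof.

\begin{lemma}\label{verify}
The flow just described satisfies (H1)--(H4) with $P=P_n$. The resulting thickness satisfies \eqref{growth}, and
\begin{equation}\label{shearsmall}
\|\cR(\psi^v_n,0)\|_{C^{m_n}}+\|\Delta\psi^v_n\|_{L^\infty}\le2^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
The operations take a total time at most $2^{-n}/50+CN_1/P_{n-2}$, so they end before $t_1-1/P_n$. On $Q_n$, the background flow is
\begin{equation*}
\psi^B=\psi^v_n+\psi^s_{n-1}+\Psi_{n-1}+\psi^s_{n-2}+\Psi_{n-2}.
\end{equation*}
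Before the shear \eqref{last}, it is tame by \eqref{universal}, since $P=1/d_{n-1}$. By \eqref{stretch} and Lemma \ref{graph}, the graph of $\cC_3$, $\Phi$ and $\log J$ are tame up to that time.

Let $I(t)$ be the projection of $\cC_1$. Let $\chi_0$ be a tame cutoff supported in $I(t_0)$ and equal to $1$ on its middle half. Vertical shears change neither $\Phi$ nor $J$. So we can choose $L=P^{-C}$ such that (H4) holds before we define $\Gamma^0_n$. The shear \eqref{last} is then tame as well, and (H1) follows.

We check that the slope of $\cC_2$ in the original variables is always $\gtrsim1$. While we use the coordinates of filament $j\in\{n-1,n-2\}$, this slope is the sum of $\gamma_j(t)\cos(x_1-a_j)\ge0$ and of a term that is at least $1/(3S_{n-1})\ge1/P$. During the two shears of duration $2^{-n}/100$, it is a convex combination of its initial and final values. At the end it equals $\pa_x\Gamma^0_n\gtrsim1$.

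To define $\Gamma$ on all of $\T$, we interpolate between the graph of $\cC_3$ and $\Gamma^0_n$, with a cutoff which is transported along the arc, equal to $1$ on $\cC_1$ and supported in $\cC_2$. This gives (H2).

Finally, the total number of rounds lies between $N_1$ and $N_1+2\log P$, and $0.9<\log\lambda<1$. Hence \eqref{stretch} gives (H3) and $\log J_0(t_1)\le3(\log P)^2$. Together with \eqref{parameters}, this proves \eqref{growth}.

For \eqref{shearsmall}, we use \eqref{cost} and the fact that the shears act at different times. The shears with duration $1/P_j$, $j=n-1,n-2$, have an affine profile $H$ of size $O(d_j+1/S_j)$, which is smaller than any fixed power of $1/P_j$. The two other shears have $\|H\|_{C^M}\le Ce^{-(n-2)^2}$ and duration $2^{-n}/100$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The older filaments enter the construction of filament $n$ only through their supports, Proposition \ref{filament}(iii) and \eqref{universal}. The constants in (H1)--(H4) therefore depend only on an upper bound for $m_n$, and not on $n$. Thus, for every $m$, there is $n_*(m)$ such that step $n$ succeeds whenever $m_n\le m$ and $n\ge n_*(m)$. We choose $n_0$ large and $m_{n_0}=m_{n_0+1}=2$. Then we let $m_n$ tend to infinity slowly enough that $n\ge n_*(m_n)$ for all $n$.

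We define
\begin{equation*}
\psi\triangleq\sum_{n\ge n_0}(\psi^v_n+\psi^s_n+\Psi_n),\qquad\theta\triangleq\sum_{n\ge n_0}\Theta_n,\qquad u\triangleq\nabla^\perp\psi,
\end{equation*}
with $\psi^v_{n_0}=\psi^v_{n_0+1}=0$. The terms of index $n$ vanish for $t\le T_n$. Hence $(u,\theta)$ is smooth on $[0,1)\times\T^2$ and vanishes at $t=0$.

Let $\psi_{<n}$ and $\theta_{<n}$ be the sums of the terms of index less than $n$. The function $\psi^v_n$ is supported in $Q_n$, at times when the older filaments are parked in their own cells. The function $\psi^s_n$ is supported in $B_n$, at times when they lie in their own bands. So neither of them meets the support of $(\psi_{<n},\theta_{<n})$.

On the support of $(\Psi_n,\Theta_n)$, we have $\theta_{<n}=0$, and $\psi_{<n}+\psi^v_n+\psi^s_n$ is the background $\psi^B_n$ of filament $n$. The nonlinear terms of $\cR$ are local, so that
\begin{equation*}
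\cR(\psi,\theta)=\sum_{n\ge n_0}\Big[\cR(\psi^v_n,0)+\cR(\psi^s_n,0)+\big(\cR(\psi^B_n+\Psi_n,\Theta_n)-\cR(\psi^B_n,0)\big)\Big].
\end{equation*}
Each term of this series is smooth on $[0,1]\times\T^2$. By \eqref{small} and \eqref{shearsmall}, its $C^{m_n}$ norm is at most $2^{1-n}$ for large $n$. Since $m_n\to\infty$, the series converges in $C^\infty([0,1]\times\T^2)$ to a pair $(\cR_1,\cR_2)$.

The function $\cR_1$ has zero mean. The mean $\bar\theta(t)$ of $\theta$ is smooth on $[0,1]$, because its derivative is the mean of $\cR_2$. We set
\begin{equation*}
F_u\triangleq\nabla^\perp\Delta^{-1}\cR_1-\bar\theta(t)e_2,\qquad F_\theta\triangleq\cR_2,
\end{equation*}
and we extend these functions smoothly, with compact support, to $t\ge1$. The vector field $\pa_tu+u\cdot\nabla u+\cD u-\theta e_2-F_u$ has zero curl and zero mean, so it is a gradient. Hence $(u,\theta)$ solves \eqref{system}.

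The functions $\Theta_n$ have disjoint supports. By Proposition \ref{filament}(ii), we have $\|\nabla\theta(t)\|_{L^\infty}\ge d_n^{-1/2}$ for $t\ge T_{n+1}$, which proves the first blow-up statement.

Next consider a cycle of strength $1$ of filament $n-1$ during the formation of filament $n$. At the point $X=Y=0$, we have $\omega=\Delta\Psi_{n-1}+\Delta\psi^s_{n-1}+\Delta\Psi_n$, and the last two terms are bounded by $1$. By Proposition \ref{filament}(iii),
\begin{equation*}
\int_0^1\|\omega(t)\|_{L^\infty}\,dt\ge\tfrac12S_{n-1}-2.
\end{equation*}
Since $S_{n-1}\ge P_{n-1}\to\infty$, the integral is infinite.

Finally, $\theta$ is bounded because $F_\theta$ is bounded. The bounds on $\|\omega\|_{L^q}$ follow by summing \eqref{small} and \eqref{shearsmall}. This completes the proof of Theorem \ref{main}.\qed

\appendix
\section{Appendix}

In this appendix, we prove the lemmas of Section 2 and justify Remark \ref{rem-two}.

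\begin{proof}[Proof of Lemma \ref{heat}]
The kernel $\cK_t$ is the periodization of the symmetric stable density, which is comparable to $t(t^{1/\alpha}+|x|)^{-1-\alpha}$ for $0<\alpha<2$ (see \cite{BG}). This gives the lower bound. From the Fourier series, the derivatives of $\cK_t$ are bounded by $Ct^{-C}$. After summations by parts, they are also bounded by $C|x|^{-C}$. The semigroup $e^{-t|\pa_x|^\alpha}$ is a contraction in $L^2$ and in $L^\infty$, and so is multiplication by a function of modulus one. The last statement then follows from Trotter's formula.
\end{proof}

\begin{proof}[Proof of Lemma \ref{expansion}]
We may assume $\lambda\ge1$. Let $B=CP^C$ be such that $2/B\le|\varphi'|\le B/2$ on the support of $g$. If $|k|\notin[\lambda/B,\lambda B]$, integrations by parts show that the $k$-th Fourier coefficient of $e^{-i\lambda\varphi}g$ is $\lesssim(\lambda+|k|)^{-N-3}\|g\|_{C^{N+3}}$.

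We may therefore replace the symbol $|k|^\alpha$ by $\lambda^\alpha\mathfrak m(k/\lambda)$, where $\mathfrak m$ is tame, supported in $[-2B,2B]$ and equal to $|\xi|^\alpha$ for $1/B\le|\xi|\le B$. The left hand side becomes
\begin{equation*}
\lambda^\alpha\int_\R\check{\mathfrak m}(z)\exp\Big(iz\int_0^1\varphi'(x-\beta z/\lambda)\,d\beta\Big)g(x-z/\lambda)\,dz.
\end{equation*}
We expand the integrand in powers of $1/\lambda$ by Taylor's formula. Its derivatives grow polynomially in $z$, while $|\check{\mathfrak m}(z)|\lesssim\jp z^{-j}$ for every $j$. The first term is $|\lambda\varphi'|^\alpha g$, and we obtain the expansion. The derivatives of the remainder are estimated by differentiating the same formulas.
\end{proof}

\begin{proof}[Proof of Lemma \ref{enhanced}]
Let $B=M^{1/20}$, and let $\Pi$ be the projection on the frequencies $|k|\le B$. Consider a time interval of length $h=B^4/M$, and normalize $\|z\|_{L^2}=1$ at its beginning. We claim that
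\begin{equation*}
D\triangleq\int\big\||\pa_x|^{\alpha/2}z\big\|_{L^2}^2dt\ge B^\alpha h/1000.
\end{equation*}
The lemma follows from this claim and from the energy identity.

Suppose that the claim fails. There are times $t'$ and $t$, in the first and in the last third of the interval, at which $\|(1-\Pi)z\|_{L^2}^2\le3/1000$. By the energy identity, $\|\Pi z(t)\|_{L^2}^2\ge0.99$. We test the equation on $[t',t]$ against
\begin{equation*}
\exp\Big(i\sin(x)\int_{t''}^tv\Big)\Pi z(t),\qquad t'\le t''\le t,
\end{equation*}
whose $H^{\alpha/2}$ norm is at most $CB^{5\alpha/2}$. With $\beta=\int_{t'}^tv$, we find
\begin{equation*}
\|\Pi z(t)\|_{L^2}^2\le\|(1-\Pi)z(t')\|_{L^2}+\|\Pi e^{-i\beta\sin x}\Pi\|_{L^2\to L^2}+C(Dh)^{1/2}B^{5\alpha/2}.
\end{equation*}
By van der Corput's lemma, all the Fourier coefficients of $e^{-i\beta\sin x}$ are $O(|\beta|^{-1/3})$. Since $|\beta|\ge B^4/3$, the second term is $O(B^{-1/3})$. The third term is $O(hB^6)=O(B^{-10})$. This is a contradiction for large $M$.
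\end{proof}

\begin{proof}[Proof of Lemma \ref{graph}]
Let $\bar u(t,x)=u^1(t,x,\Gamma)$ and $D_t=\pa_t+\bar u\pa_x$. Then
\begin{equation*}
D_t\Gamma=u^2(t,x,\Gamma),\qquad D_t\Phi_{t',t}=0,\qquad D_t\log J_{t,t'}=\bar u_x.
\end{equation*}
We differentiate the first equation $l\ge2$ times in $x$. Incompressibility gives $\pa_2u^2-\Gamma_x\pa_2u^1=-\bar u_x$, so that
\begin{equation*}
D_t\pa_x^l\Gamma+(l+1)\bar u_x\pa_x^l\Gamma=q_l.
\end{equation*}
Here $q_l$ is linear in the derivatives of $u$ of order at most $l$, and polynomial in $\Gamma_x,\dots,\pa_x^{l-1}\Gamma$. The integrating factor is $J_{t,t'}^{-l-1}\le B^{l+1}$, and the first statement follows by induction on $l$.

The same argument applies to $\pa_x^l\Phi_{t',t}$ and $\pa_x^l\log J_{t,t'}$, with the integrating factor $J^{-l}$. The time derivatives are obtained from the three equations. This proves the second statement.
\end{proof}

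\begin{proof}[Proof of Remark \ref{rem-two}]
We follow \cite{DP,PZ}. Let $\alpha=2$. The temperature is bounded. We multiply \eqref{vorticity} by $|\omega|^{q-2}\omega$ and integrate by parts in $x_1$. This gives $\|\omega\|_{L^q}\le C\sqrt q$ for all $q\ge2$, and $\pa_1\omega\in L^2([0,T);L^2)$.

Let $S_j$ be a smooth cutoff at frequency $2^j$, $j\ge2$. By Bernstein's inequality,
\begin{equation*}
\|S_j\omega\|_{L^\infty}\le C\sqrt j,\qquad\|S_j\pa_1u\|_{L^\infty}\le C\sqrt j\,\|\pa_1\omega\|_{L^2}.
\end{equation*}
Every entry of $\nabla u$ is a linear combination of $\omega$ and of the components of $\pa_1u$. Hence, with $Z\triangleq e+\|\nabla\omega\|_{L^4}^2+\|\nabla\theta\|_{L^4}^2$,
\begin{equation*}
\|\nabla u\|_{L^\infty}\le C(1+\|\pa_1\omega\|_{L^2})\log Z.
\end{equation*}
We differentiate the equations for $\omega$ and $\theta$ and make the same integration by parts in the $L^4$ estimate. This gives $Z'\le C(1+\|\nabla u\|_{L^\infty})Z$. By Gr\"onwall's Lemma, $Z$ is bounded on $[0,T)$, and therefore $\nabla u\in L^1([0,T);L^\infty)$.
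\end{proof}

\end{document}
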